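\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\KK}{\mathcal K}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\hh}{\mathsf H}
\newcommand{\cv}{c^{1/r}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\wt}{\widetilde}
\newcommand{\om}{\omega}
\newcommand{\de}{\delta}
\newcommand{\bde}{\bar\delta}
\newcommand{\pa}{\partial}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newenvironment{rem}{\vspace{3mm}\noindent{\bf Remark.}}{\vspace{3mm}}

\begin{document}

\title[Uniqueness of Witten's top Chern class]{Uniqueness of Witten's top Chern class on the moduli space of higher spin curves}
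\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the algebraic Witten's top Chern class is the only class satisfying the axioms of Jarvis, Kimura and Vaintrob. This holds on the moduli space of $r$-spin curves itself, in rational Chow groups and in cohomology, in every characteristic not dividing $r$.
\end{abstract}
\maketitle

This paper continues the work of Polishchuk \cite{P}, who showed that the algebraic Witten's top Chern class $\cv$ of \cite{PV} is a spin virtual class in the sense of Jarvis, Kimura and Vaintrob \cite{JKV}. Our goal is to prove the converse: \emph{$\cv$ is the only spin virtual class} (Theorem \ref{main}). The result holds for all $r\ge2$ and all genera, on the moduli space of $r$-spin curves itself, and in rational Chow groups as well as in cohomology. The ground field may have any characteristic not dividing $r$, and the convexity axiom is needed only in genus zero. In particular, Mochizuki's analytic class \cite{Mo}, which satisfies the axioms, is the cohomology class of $\cv$, as was anticipated in \cite{P}.

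The cases $g=0$ and $r=2$ were treated in \cite{JKV}. Faber, Shadrin and Zvonkine \cite{FSZ} determined the intersection numbers of Witten's class from its formal properties. The closest earlier result is due to Pandharipande, Pixton and Zvonkine \cite[Theorem 3]{PPZ}: the \emph{push-forward} of a spin virtual class to $\Mb_{g,n}$ is unique in \emph{cohomology}. Their proof rests on Teleman's topological classification of semisimple theories \cite{T}. It does not apply to Chow groups, and it does not see how the class depends on the spin structure. Before push-forward, particular constructions have been compared directly: Chang, Li and Li \cite{CLL} identified their class with $\cv$ and, in homology, with that of Fan, Jarvis and Ruan.

One difficulty is that the axioms do not prescribe the restriction of the class to the boundary. They give only its average over the ways of gluing the spin structure at a node. Our method is to increase the number of marked points. We let points of twist $1$ collide, as in the wall-crossing of \cite{RR}, \cite{Zh}, and find identities relating the classes with $N$ and $N+r$ such points. For $N\ge 2g-2$ the Abel map gives enough control of the Chow groups of the fibres over $\Mb_g$ to reduce the problem to a few intersection numbers, which are computed by degeneration. Here we use the Pontryagin ring of symmetric powers studied by Moonen and Polishchuk \cite{MP}, the generalized Jacobians of geometric class field theory \cite{Se}, and cycles introduced by Schoen \cite{Sch}.

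The plan is as follows. Section \ref{lemsec} contains two general lemmas on cycles. In section \ref{axsec} we recall the axioms and state the theorem, and in section \ref{collsec} we derive the collision identities. Fibres over singular and smooth curves are studied in sections \ref{singsec} and \ref{smsec}, and the proof is completed at the end of the latter.

\section{Some lemmas on algebraic cycles}\label{lemsec}

We fix $r\ge2$ and an algebraically closed field $k$ whose characteristic does not divide $r$. Chow groups have rational coefficients. The symbol $\hh^d(X)$ stands for any one of $A^d(X)$, $H^{2d}(X,\Q_\ell(d))$ with $\ell\neq\operatorname{char}k$, or $H^{2d}(X,\Q)$ when $k=\mathbb C$. We identify these groups for a Deligne--Mumford stack and for its coarse space. Thus a map between the coarse spaces of smooth proper stacks induces a pull-back and a push-forward, the latter defined using the fundamental classes of the stacks.

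The first lemma is a version of the spreading argument of Bloch and Srinivas \cite{BS}. Let $Z$ be a disjoint union, possibly infinite, of projective coarse spaces of smooth proper stacks. Let $Z\to P$ be a map to a projective variety, and let $\alpha$ be a class in $\hh^*$ on $Z$, of pure codimension on each component. For a smooth projective variety $B$ over $P$ and $\wt z\in A_*(Z\times_PB)$ put
$$\wt z(\alpha)=\pr_{B*}(\pr_Z^*\alpha\cap\wt z)\in\hh^*(B).$$
By a geometric point of $P$ we mean a point $s$ with values in an algebraically closed field $K$ of finite transcendence degree over $k$. A \emph{model} of $s$ is a variety $B$ as above with an algebraic extension $k(B)\subset K$ inducing $s$. By de Jong's theorem on alterations \cite{dJ}, models exist, any two are dominated by a third, and every class on the fibre $Z_s$ extends over some model.

We call $z\in A_*(Z_s)$ \emph{null} if it has an extension $\wt z$ over some model with $\wt z(\alpha)=0$. The operation $\wt z\mapsto\wt z(\alpha)$ commutes with pull-back to a larger model, so null classes form a subspace.

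\begin{lem}\label{nulllem}
{\rm (i)} If all classes on all geometric fibres are null, then $\alpha=0$.

{\rm (ii)} Let $z$ be a cycle on $Z_s$ whose dimension is the codimension of $\alpha$. If $\alpha$ has integral zero over the specializations of $z$ to general closed points of a model, then $z$ is null. If $K=k$ and $z$ is null, then $\int_z\alpha=0$.

{\rm (iii)} Let $Z'\subset Z$ be open and closed, and suppose that all classes on $Z'_{s_0}$ are null for some $s_0\in P(k)$. Then $\alpha$ has integral zero over every member of a family of cycles in the fibres of $Z'\to P$, parametrized by a smooth irreducible variety dominating $P$.
\end{lem}

\begin{proof}
(i) We show that $\wt z(\alpha)=0$ for all $B$ and $\wt z$, by induction on $\dim B$. Pull-back along an alteration of $B$ is injective on $\hh^*$. After such a pull-back, the hypothesis allows us to subtract from $\wt z$ a class killing $\alpha$ so that the difference vanishes on the generic fibre. The difference is then a sum of push-forwards from spaces $Z\times_PB_i$, with $B_i$ smooth projective of smaller dimension, so it also kills $\alpha$. Now take for $\wt z$ the graph of an alteration of a component of $Z$.

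(ii) In this case $\wt z(\alpha)\in\hh^0(B)$ is a number. It equals the integral of $\alpha$ over the restriction of $\wt z$ to any closed point of $B$.

(iii) Extend the family over a smooth projective alteration $B$ of a compactification of the parameter space, chosen so that $B$ maps to $P$. This map is surjective, so the number $\wt z(\alpha)$ can be computed over $s_0$.
\end{proof}

Now let $C$ be a smooth projective curve of genus $g\ge1$ over an algebraically closed field, with a point $p$ and Jacobian $J$. Put
$$R=\bigoplus_{N\ge0}R_N,\qquad R_N=A_*(C^N)_{\mathfrak S_N}=A_*(\Sym^NC).$$
The exterior product makes $R$ a commutative ring, graded by the \emph{weight} $N$ and by dimension. Let $t=[p]$ and $u=[C]$ in $R_1$. Let $e_m\in R_m$ be the class of the small diagonal of $C^m$, so that $e_1=u$, and set $\theta=e_2-2tu$.

Let $\pa_t$ be the sum over $j$ of the push-forwards forgetting the coordinate $x_j$, and $\pa_u$ the sum over $j$ of the restrictions to $x_j=p$. These are commuting derivations which lower the weight by one, and $\pa_tt=\pa_uu=1$, $\pa_tu=\pa_ut=0$. By Taylor's formula,
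$$R=\KK[t,u],\qquad \KK=\bigoplus_n\KK_n=\ker\pa_t\cap\ker\pa_u$$
(cf.\ \cite{MP}). The space $\KK_n$ consists of the symmetric classes on $C^n$ killed in each factor by the projectors $p\times C$ and $C\times p$. So it is the Chow group of the motive $\Sym^nh^1(C)$. By the theorem of Shermenev and K\"unnemann \cite{Sh}, \cite{Ku}, this motive is isomorphic to $h^n(J)$. It vanishes for $n>2g$, and for $n=2g$ it is the $g$-th power of the Lefschetz motive.

We have $\theta\in\KK_2$. The cohomology class of $\theta$ is a non-zero multiple of the symplectic form in $\Lambda^2H^1(C)$, so $\theta^g\ne0$. Therefore
\begin{equation}\label{top}
\KK_{2g}=\Q\,\theta^g,\qquad \KK_n=0\ \text{ for } n>2g.
\end{equation}
For $f\in R_N$ define
\begin{align*}
Q_1(f)&=r\,t^{r-1}uf-\pa_u(uf),\\
Q_2(f)&=r\,e_{r-1}tf-\pa_t(tf),\\
Q_3(f)&=r\,e_rf-(N+2-2g)f.
\end{align*}

\begin{lem}\label{ringlem}
Every element of $R_N$ is a linear combination of elements $Q_i(f)$ and of monomials $\theta^gt^au^b$ with $a+1=(r-1)(b+1)$, where the elements $f$ and the monomials have weights in $N+r\Z_{\ge0}$.
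\end{lem}

\begin{proof}
Let $I\subset R$ be the ideal generated by the $\KK_n$ with $n>0$, so that $R/I=\Q[t,u]$. For reasons of weight and dimension, $e_m$ is a multiple of $t^{m-1}u$ modulo $I$. Since $\pa_te_m=me_{m-1}$ for $m\ge2$, we get $e_m\equiv mt^{m-1}u$. Hence
$$\epsilon:=e_r-te_{r-1}-t^{r-1}u\in I.$$
For $f=\phi\, t^au^b$ with $\phi\in\KK_n$ we have
$$Q_3(f)-Q_2(f)-Q_1(f)=r\epsilon f+(2g-n)f.$$
If $n<2g$, this expresses $f$ through the $Q_i(f)$ and an element of $\bigoplus_{n'>n}\KK_{n'}[t,u]$ whose weight is larger by $r$. So we are reduced to $n=2g$. In this case $If=0$ by \eqref{top}, and
$$Q_2(f)-(r-1)Q_1(f)=\big((r-1)(b+1)-(a+1)\big)f.$$
This leaves only the stated monomials.
\end{proof}

\section{Spin virtual classes}\label{axsec}

We use Chiodo's description of spin structures \cite{Ch}. Let $C\to B$ be a versal family of nodal curves of genus $g$ over a smooth stack. Extracting $r$-th roots of the smoothing parameters of the nodes gives a smooth stack $B(r)$ with the same coarse space. It carries a twisted curve $\CC$ with stabilizer $\mu_r$ at every node. Let $M$ be a line bundle on $C$ of degree divisible by $r$. Then the $r$-th roots $T$ of $M$ in $\Pic(\CC)$ form a torsor over $B(r)$ under $\Pic(\CC)[r]$, which is a finite \'etale group scheme of order $r^{2g}$.

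For $B=\Mb_{g,n}$ and $M=\om(-\sum a_ix_i)$ we denote this torsor by $S_{g,a}$. Here $|a|:=\sum a_i\equiv 2g-2 \pmod r$, and the $a_i$ are called the \emph{twists}. The coarse space of $S_{g,a}$ is the normalization of the coarse space of $\Mb_{g,n}$ in the space of smooth $r$-spin curves. So it is also the coarse space of the stack used in \cite{JKV} and \cite{P}. The map $S_{g,a}\to\Mb_{g,n}$ is flat of degree $r^{2g}$.

Let $\iota:\pa S_{g,a}\to S_{g,a}$ be the normalized boundary, that is, the smooth stack of spin curves with a chosen branch $h$ of a node. For $\lambda\in\Gm$ let $L_{h,\lambda}$ be the line bundle on $C$ obtained from $\OO_C$ by regluing the branch $h$ by $\lambda$. The group $\mu_r$ acts on $\pa S_{g,a}$ by $T\mapsto T\otimes L_{h,\zeta}$. We write $\Av$ for the average over this action. The action is trivial if the node is separating.

A node is \emph{Ramond} if its stabilizer acts trivially on $T$. Cutting any other node gives a possibly disconnected spin curve with two new markings, of twists $b$ and $r-2-b$ with $0\le b\le r-2$. Let $\nu$ be the resulting map from a component of $\pa S_{g,a}$ to a space of spin curves or to a product of two such spaces.

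An \emph{$r$-spin virtual class} with values in $\hh^*$ is a collection
$$c_g(a)\in\hh^{D}(S_{g,a}),\qquad D=\frac{(r-2)(g-1)+|a|}{r},$$
defined for $2g-2+n>0$ and $a\in\{0,\dots,r-1\}^n$. It must be compatible with permutations of the markings and satisfy the following axioms.

\begin{itemize}
\item[(A1)] \emph{Convexity in genus zero.} The class $c_0(a)$ is the top Chern class of the bundle with fibres $H^1(\CC,T)^\vee$.
\item[(A2)] \emph{Cutting edges.} On the Ramond components of $\pa S_{g,a}$ one has $\Av\iota^*c=0$. On the other components $\Av\iota^*c$ equals $\nu^*c$ for a non-separating node and $\nu^*(c\boxtimes c)$ for a separating one.
\item[(A3)] \emph{Vanishing.} If some $a_i=r-1$, then $c_g(a)=0$.
\item[(A4)] \emph{Forgetting tails.} One has $c_g(0,a)=\pi^*c_g(a)$, where $\pi$ forgets the first marking.
\end{itemize}

Every spin virtual class in the sense of \cite[Definition 4.1]{JKV} satisfies these axioms. The cutting axiom is stated there as a formula for the push-forward along a finite map whose fibres are the orbits of $\mu_r$, and pulling that formula back gives (A2). The convexity axiom is imposed there in all genera, which we will not need.

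\begin{thm}\label{main}
For every $r\ge2$ there is exactly one $r$-spin virtual class with values in $\hh^*$. In particular, every spin virtual class in the rational Chow groups equals $\cv$, and every spin virtual class in cohomology is the cycle class of $\cv$.
\end{thm}

We normalize the sign $(-1)^D$ of $\cv$ so that (A1) holds. In characteristic $0$ or greater than $r$, the existence statement is the theorem of \cite{PV} and \cite{P}. In the remaining characteristics we define $\cv$ by specialization from the fraction field of the Witt ring of $k$. The stacks involved are smooth and proper over this ring, and specialization commutes with pull-backs and Chern classes. So the axioms are preserved.

The rest of the paper proves uniqueness. Let $c$ and $c'$ be two $r$-spin virtual classes. They agree in genus zero by (A1). Besides this we will use only the following well-known values (see \cite[Section 0.6]{PPZ}), where $\langle a\rangle=\int_{\Mb_{0,n}}c_0(a)$:
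\begin{equation}\label{values}
\langle a_1,a_2,a_3\rangle=1\ \text{ if } a_1+a_2+a_3=r-2,\qquad
\langle 1,1,r-2,r-2\rangle=\frac1r\ \ (r\ge3).
\end{equation}

We fix $g\ge1$, assume that $c=c'$ in all genera less than $g$, and put
$$\de(a)=c_g(a)-c'_g(a).$$
For a set $I$ of at least two markings, let $\Delta_I$ be the boundary divisor on which the points of $I$ lie on a rational tail. Let $b_I\in\{0,\dots,r-1\}$ be the residue of $\sum_{i\in I}a_i$ modulo $r$. By (A2),
\begin{equation}\label{tail}
\de(a)|_{\Delta_I}=\de(b_I,a_{I^c})\boxtimes c_0(a_I,r-2-b_I),
\end{equation}
where the right-hand side is zero if $b_I=r-1$. For a node which does not cut off a rational tail, cutting produces only genera less than $g$. Hence
\begin{equation}\label{cusp}
\Av\iota^*\de(a)=0\quad\text{on all other components of }\pa S_{g,a}.
\end{equation}

\begin{lem}\label{lowlem}
If $g=1$, then $\de(0)=0$. If $r=2$, then $\de(a)=0$ for all $a$.
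\end{lem}

\begin{proof}
Let $g=1$. The class $\de(0)$ is a locally constant function on $S_{1,(0)}$. The components of this space are indexed by the order $e$ of $T\in\Pic(\CC)[r]\simeq(\Z/r)^2$. Over the nodal cubic the bundles $L_{h,\zeta}$ form a cyclic subgroup of order $r$, which is a direct summand. By \eqref{cusp}, the sum of $\de(0)$ over each of its cosets is zero. A coset of order $e$ in the quotient contains an element of order $e$, and all its elements have order divisible by $e$. Descending induction on $e$ gives $\de(0)=0$.

Let $r=2$. By (A3), (A4) and the first assertion, we may assume that $g\ge2$ and there are no markings. Then $D=0$. Every component of the moduli space surjects onto $\Mb_g$, so it contains a curve with a separating node. There $\de$ vanishes by \eqref{cusp}.
\end{proof}

From now on $r\ge3$.

\section{Collisions of marked points}\label{collsec}

Let $\HH_n$ be Hassett's stack \cite{H} of curves of genus $g$ with $n$ markings of very small weight, where $n\ge1$ if $g=1$. The markings are smooth points which may coincide. The curves have no rational tails. Every \emph{bridge}, that is, every component whose normalization is a rational curve with exactly two branches of nodes, carries a marking. The stack $\HH_n$ is smooth and proper with projective coarse space, and $\HH_{n+1}$ is its universal curve.

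Let $Y_a\to\HH_n(r)$ be the torsor of $r$-th roots of $\om(-\sum a_ix_i)$. Twisting $T$ by the markings shows that $Y_a$ depends only on $a$ modulo $r$. We define $\iota:\pa Y_a\to Y_a$ and $\Av$ as before. The coarse space of $Y_a$ is normal and finite over that of $\HH_n$. So a map of Hassett spaces which lifts to the spaces of roots over smooth curves lifts everywhere on coarse spaces. Identities between such maps can be checked over smooth curves.

The contraction of rational tails $\Mb_{g,n}\to\HH_n$ does not change the curve near the surviving nodes. It therefore lifts to a map $\Mb_{g,n}(r)\to\HH_n(r)$. The pull-back of $Y_a$ and the cover $S_{g,a}$ are finite \'etale over the normal stack $\Mb_{g,n}(r)$, and they agree over $\MM_{g,n}$. Hence they are isomorphic, compatibly with the pull-back isomorphism of the groups $\Pic(\CC)[r]$. We obtain a proper birational map
$$\rho:S_{g,a}\to Y_a,$$
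which is an isomorphism outside the divisors $\Delta_I$. Put $\bde(a)=\rho_*\de(a)$.

The base change of $\pa Y_a$ under $\rho$ is the union of the components of $\pa S_{g,a}$ appearing in \eqref{cusp}, and this identification is $\mu_r$-equivariant. Hence
\begin{equation}\label{cuspY}
\Av\iota^*\bde(a)=0\quad\text{on }\pa Y_a.
\end{equation}
The coarse spaces of $S_{g,(0,a)}$ and $Y_{(0,a)}$ are those of the universal (untwisted) curves over $S_{g,a}$ and $Y_a$. The first of these curves maps birationally onto the pull-back of the second. So (A4) and flat base change give
\begin{equation}\label{unit}
\bde(0,a)=\pi^*\bde(a).
\end{equation}

\begin{lem}\label{colllem}
Let $a'=(a_1+a_2,a_3,\dots,a_n)$, and let $d:Y_{a'}\to Y_a$ be the embedding of the divisor $x_1=x_2$. Then
\begin{equation}\label{coll}
d^*\bde(a)=\sum_{I\supset\{1,2\}}\langle a_I,r-2-b_I\rangle\; d_{I*}\,\bde(b_I,a_{I^c}),
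\end{equation}
where $d_I$ embeds the locus in $Y_{a'}$ on which all points of $I$ coincide. The term of $I$ vanishes unless $b_I\le r-2$ and
\begin{equation}\label{dimcond}
\sum_{i\in I}a_i=b_I+r(|I|-2).
\end{equation}
\end{lem}

\begin{proof}
The divisor $x_1=x_2$ of $\HH_n$ pulls back to the Cartier divisor $\sum_{I\supset\{1,2\}}\Delta_I$ of $\Mb_{g,n}$. The flat pull-back of $[\Delta_I]$ to $S_{g,a}$ is the image of the fundamental class of $S_{g,(b_I,a_{I^c})}\times\Mb_{0,|I|+1}$. Indeed, over a general point of $\Delta_I$ a root is the same thing as a root on the component of genus $g$, and both cycles have degree $r^{2g}$ over $\Delta_I$. Now apply \eqref{tail} and push forward, integrating over $\Mb_{0,|I|+1}$. Condition \eqref{dimcond} says that the codimension of $c_0(a_I,r-2-b_I)$ equals $\dim\Mb_{0,|I|+1}$.
\end{proof}

For $N\equiv2g-2\pmod r$, with $N\ge0$ and $N>0$ if $g=1$, we write
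$$Y_N=Y_{(1^N)},\qquad \de_N=\bde(1^N),\qquad D_N=g-1+\frac{N-2g+2}{r}.$$
The class $\de_N$ is symmetric and has codimension $D_N$. Consider the space $W_N=Y_{(r-1,1^{N+1})}$, with markings $x,x_0,\dots,x_N$. Let $i:W_N\to Y_{N+r}$ be the embedding which repeats the point $x$ exactly $r-1$ times. Let $d_j:Y_{(0,1^N)}\to W_N$ be the embedding of the divisor $x=x_j$, and put $m=i\circ d_0$. On $Y_{(0,1^N)}$, with markings $x,x_1,\dots,x_N$, let $\psi$ be the cotangent class at $x$, and set
$$\gamma=\sum_{j=1}^N[x=x_j]-\psi.$$

\begin{lem}\label{wardlem}
One has
\begin{align}
i^*\de_{N+r}&=\frac1r\sum_{j=0}^Nd_{j*}\pi^*\de_N,\label{ward}\\
m^*\de_{N+r}&=\frac1r\,\gamma\cdot\pi^*\de_N.\label{desc}
\end{align}
\end{lem}

\begin{proof}
Apply Lemma \ref{colllem} to $a=(b,1,\dots,1)$ with $1\le b\le r-2$. Condition \eqref{dimcond} requires
$$(r-1)(|I|-2)\le b+1\le r-1.$$
So either $|I|=2$, or $|I|=3$ and $b=r-2$. If $b<r-2$, then \eqref{values} gives $d^*\bde(a)=\bde(a')$. After $r-3$ such collisions we pass from $\de_{N+r}$ to $\bde(r-2,1^{N+2})$. In the next collision the term with $|I|=2$ vanishes, since $b_I=r-1$. Each term with $|I|=3$ has $b_I=0$ and coefficient $1/r$. Together with \eqref{unit} this proves \eqref{ward}.

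Now apply $d_0^*$ to \eqref{ward}. The normal bundle of $d_0$ has class $-\psi$, so the term $j=0$ gives $-\psi\cdot\pi^*\de_N$. The other divisors are transversal to $d_0$. By the symmetry of $\de_N$ they give $[x=x_j]\cdot\pi^*\de_N$.
\end{proof}

The main step in the proof of Theorem \ref{main} is the following result.

\begin{thm}\label{bigN}
One has $\de_N=0$ for all $N\ge2g-2$ with $N>0$.
\end{thm}

To prove it we use the setting of Lemma \ref{nulllem}. Let $Z_N$ be the coarse space of $[Y_N/\mathfrak S_N]$. Its points are triples $(C,E,T)$, where $E$ is an effective divisor of degree $N$ in the smooth locus of $C$ and $T^r\simeq\om_C(-E)$. Let $Z$ be the disjoint union of the $Z_N$ with $N\ge2g-2$, $N>0$, and let $\alpha$ be given by the classes $\de_N$. Let $P$ be the coarse space of $\Mb_g$, or of $\Mb_{1,1}$ if $g=1$. The map $Z\to P$ is given by stabilization, or by the $j$-invariant if $g=1$.

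We must show that all classes on the geometric fibres $Z_s$ are null. Extending a class $w$ over a model and using the projection formula, we deduce from \eqref{ward}, \eqref{desc} and \eqref{cuspY} that the images in $Z_s$ of the following classes are null:
\begin{align}
&r\,i_*w-\sum_j\pi_*d_j^!w, && w\in A_*((W_N)_s),\label{n1}\\
&r\,m_*w-\pi_*(\gamma\cap w), && w\in A_*((Y_{(0,1^N)})_s),\label{n2}\\
&\sum_{\zeta\in\mu_r}\iota_*\zeta_*w, && w\in A_*((\pa Y_N)_s).\label{n3}
\end{align}

\section{Fibres over singular curves}\label{singsec}

\begin{thm}\label{singthm}
If the geometric point $s$ corresponds to a singular curve, then every class on $Z_s$ is null.
\end{thm}

We stratify $Z_{N,s}$ by the isomorphism class of the curve $C$ together with the degrees $N_v$ of $E$ on its components $C_v$. There are finitely many strata, and the boundary of a stratum consists of strata with more nodes. Fix a stratum $U$, and put
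$$X=\prod_v\Sym^{N_v}C_v^\circ,$$
where $C_v^\circ$ is the complement of the nodes in $C_v$. Let $\wt X\to X$ be the finite \'etale cover of $r$-th roots of $\om_C(-E)$ on the twisted curve $\CC$. It maps onto $U$. For each branch $h$ of a node, $\mu_r$ acts on $\wt X$ over $X$ by $T\mapsto T\otimes L_{h,\zeta}$. We denote the corresponding average by $\Av_h$.

The identity component $G$ of $\operatorname{Aut}(C)$ is a torus with one factor for each bridge. Identify $C_v^\circ$ with $\Gm$ for each bridge. Let $X^0\subset X$ be the locus where the product of the points of $E$ on each bridge equals $1$. It is a smooth complete intersection which meets every $G$-orbit in a finite non-empty set. Its preimage $\wt X^0\subset\wt X$ maps finitely onto $U$. Let
$$\varphi:A_*(\wt X)\to A_*(\wt X^0)\to A_*(U)$$
be the Gysin restriction followed by the push-forward.

\begin{lem}\label{avlem}
The map $\varphi$ is surjective. For every branch $h$ and every $z\in A_*(\wt X)$, the class $\varphi(\Av_hz)$ is the restriction of a null class supported on the closure of $U$.
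\end{lem}

\begin{proof}
Let $V\subset U$ be a subvariety, and choose a subvariety $V^0\subset\wt X^0$ mapping onto it. Take the image of $V^0$ in $X$, sweep it out by $G$, and take the preimage in $\wt X$. Let $V^1$ be an irreducible component of this preimage containing $V^0$. Since $U$ is finite over the space of isomorphism classes of pairs $(C,E)$, the variety $V^1$ maps onto $V$. It meets $\wt X^0$ properly, so $\varphi[V^1]$ is a positive multiple of $[V]$.

The Gysin restriction commutes with $\mu_r$. So for the second assertion it suffices to consider the average of a subvariety of $\wt X^0$. Ordering the points of $E$ and marking the branch $h$ gives a map from a finite cover of this subvariety to $(\pa Y_N)_s$, compatible with regluing. Apply \eqref{n3} to the closure of its image.
\end{proof}

We will use the fact that $\Gm$ acts trivially on the Chow groups of any scheme on which it acts. This holds because any two points of $\Gm$ are rationally equivalent.

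\begin{lem}\label{gluelem}
Suppose that $N_v>\deg\om_C|_{C_v}$, and let $h$ be a branch of a node lying on $C_v$. Then $\Av_h$ is the identity on $A_*(\wt X)$.
\end{lem}

\begin{proof}
Let $C'$ be the normalization of $C_v$, and $\mathfrak m\subset C'$ the reduced divisor of branches of nodes. It is non-empty because $C$ is connected and singular. Let $\Pi$ be the scheme of pairs $(L,\tau)$, where $L$ is a line bundle of degree $N_v$ on $C'$ and $\tau$ is a trivialization of $L|_{\mathfrak m}$. The fibre over $(L,\tau)$ of the Abel map
$$\Sym^{N_v}C_v^\circ\to\Pi,\qquad E_v\mapsto(\OO(E_v),1),$$
consists of the sections of $L$ that restrict to $\tau$. Our assumption says that $\deg L(-\mathfrak m)>2g(C')-2$, so $H^1(L(-\mathfrak m))=0$. Hence the Abel map is an affine bundle. Writing $X=\Sym^{N_v}C_v^\circ\times X'$, we get an affine bundle $X\to\Pi\times X'$.

Using $\tau$, we glue $L$ to itself and to the trivial bundles on the other components. This gives a line bundle on $C$, which for the image of $E_v$ is $\OO_C(E_v)$. So $\wt X$ is the pull-back of a cover of roots $\wt\Pi\to\Pi\times X'$. The group $\Gm$ acts on $\wt\Pi$: an element $\lambda$ tensors $T$ with $L_{h,\lambda}$ and rescales $\tau$ at $h$ by the corresponding factor $\lambda^{\pm r}$. Its subgroup $\mu_r$ acts by regluing. Thus regluing acts trivially on $A_*(\wt\Pi)$. The flat pull-back $A_*(\wt\Pi)\to A_*(\wt X)$ is surjective and $\mu_r$-equivariant, which proves the lemma.
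\end{proof}

Let $F\subset Z$ be the locus where $C$ is singular and $\om_C(-E)$ has non-zero degree on some component. It is closed. Since $N\ge2g-2$, every stratum in $F_s$ satisfies the hypothesis of Lemma \ref{gluelem} for some $v$. Using Lemmas \ref{avlem} and \ref{gluelem}, the localization sequence and descending induction on the number of nodes, we obtain:
\begin{equation}\label{Fnull}
\text{every class supported on $F_s$ is null.}
\end{equation}
This proves Theorem \ref{singthm} for $N>2g-2$, and in particular for $g=1$.

For the rest of this section let $N=2g-2$ and $g\ge2$, so that $D_N=g-1$. For a stable curve $C$, let $|\om_C|^\circ\subset|\om_C|$ be the set of differentials which vanish at no node. For $T\in\Pic(\CC)[r]$ let $\Sigma_{C,T}$ be the closure of the push-forward of $|\om_C|^\circ\times\{T\}$ to $Z_N$. This is a cycle of dimension $g-1$, possibly zero. For smooth $C$ these cycles go back to Schoen \cite{Sch}.

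\begin{lem}\label{spanlem}
If $s$ corresponds to a singular stable curve $C$, then $A_*(Z_{N,s})$ is spanned by null classes and the cycles $\Sigma_{C,T}$.
\end{lem}

\begin{proof}
The complement of $F_s$ in $Z_{N,s}$ is a single stratum, on which the curve is $C$ and $E$ has the multidegree of $\om_C$. Let $\Pic^0(C)$ be the group of line bundles of multidegree zero. Consider the map
$$X\to\Pic^0(C),\qquad E\mapsto M=\om_C(-E).$$
Its fibre over $\OO_C$ is $|\om_C|^\circ$. For $M\neq\OO_C$ we have $H^0(M)=0$, so $h^0(\om_C\otimes M^{-1})=g-1$.

Choose a branch $h$ of a node, and rigidify the universal bundle $\om_C\otimes M^{-1}$ at this node. The sections taking the value $1$ there form an affine bundle over an open subset of $\Pic^0(C)\setminus\{\OO_C\}$. The scheme $X\setminus|\om_C|^\circ$ is open in this affine bundle.

Put $\wt J=\{T\in\Pic(\CC):T^r\in\Pic^0(C)\}$. It follows that the flat pull-back from $A_*(\wt J)$ to the Chow group of the part of $\wt X$ over $X\setminus|\om_C|^\circ$ is surjective. Regluing at $h$ extends to an action of $\Gm$ on $\wt J$, so it acts trivially on both groups. Therefore, for every $z\in A_*(\wt X)$, the class $z-\Av_hz$ is supported on the disjoint union of the sets $|\om_C|^\circ\times\{T\}$. Each of them is open in an affine space, so its Chow group is spanned by the fundamental class. Now use Lemma \ref{avlem} and \eqref{Fnull}.
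\end{proof}

\begin{lem}\label{schoenlem}
The cycles $\Sigma_{C,T}$ are null for all stable curves $C$, smooth or singular.
\end{lem}

\begin{proof}
General specializations of such a cycle are cycles of the same kind. By Lemma \ref{nulllem}(ii), it suffices to show that $\de_N$ has integral zero over $\Sigma_{C,T}$ for $C$ defined over $k$.

If a stable curve has a separating node, then every section of its dualizing sheaf vanishes there, and $|\om|^\circ$ is empty. By Lemma \ref{spanlem}, all classes on the corresponding fibre are null. The pairs $(C,T)$ with $C$ smooth form a finite \'etale cover of $\MM_g$, each component of which dominates $P$. So the integral vanishes for smooth $C$ by Lemma \ref{nulllem}(iii).

If $C$ is singular, deform $(\CC,T)$ over a smooth pointed curve $B$ to pairs $(C_b,T_b)$ with $C_b$ smooth. The family of the sets $|\om_{C_b}|^\circ\times\{T_b\}$, including the special one, is smooth over $B$, and we claim that its map to $(Z_N\setminus F)\times_PB$ is proper. Indeed, suppose that a family of canonical divisors over a discrete valuation ring has its limit outside $F$. Then the curves of the family are stable, and $\om(-E)$ has multidegree zero and is generically trivial. It is therefore trivial, and the limit divisor lies in $|\om|^\circ$.

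Consequently the limit of the cycles $\Sigma_{C_b,T_b}$ is the sum of $\Sigma_{C,T}$ and a cycle supported on $F_s$. The integral of $\de_N$ over the limit is zero by the smooth case. Its integral over the second summand is zero by \eqref{Fnull}.
\end{proof}

Lemmas \ref{spanlem} and \ref{schoenlem} complete the proof of Theorem \ref{singthm}.

\section{Fibres over smooth curves}\label{smsec}

\begin{thm}\label{smthm}
If the geometric point $s$ corresponds to a smooth curve $C$, then every class on $Z_s$ is null.
\end{thm}

Choose a point $p\in C$. Let $\wt X_N\to\Sym^NC$ be the $J[r]$-torsor of $r$-th roots of $\om_C(-E)$. The map $\wt X_N\to Z_{N,s}$ is proper and surjective, so it is surjective on Chow groups. We call a class on $\wt X_N$ null if its image is null.

\begin{lem}\label{pulllem}
Every class on $\wt X_N$ pulled back from $\Sym^NC$ is null.
\end{lem}

\begin{proof}
For $f\in A_*(C^N)$, pull $f$ back to the cover of roots over $C^N$ and push it forward to $Z_{N,s}$. The result $[f]$ depends only on the image of $f$ in $R_N$. We have to show that all classes $[f]$ are null.

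The covers of roots are compatible with base change under the maps $i$, $d_j$, $m$ and $\pi$. In \eqref{n1} take for $w$ the image of the pull-back of $p\times(uf)$, and then of $C\times(tf)$, from $C\times C^{N+1}$. We obtain the classes $[Q_1(f)]$ and $[Q_2(f)]$. In \eqref{n2} take $w$ coming from $C\times f$. Since $\gamma$ has degree $N+2-2g$ on the fibres of $\pi$, we obtain $[Q_3(f)]$. So these three classes are null.

By Lemma \ref{ringlem} it remains to consider the monomials $\theta^gt^au^b$ with $a+1=(r-1)(b+1)$. Such a monomial has weight
$$N'=2g+a+b=2g-2+r(b+1)$$
and dimension $g+b$, which is exactly $D_{N'}$. It is a linear combination of monomials in $t$, $u$ and $e_2$, so it moves in a family of cycles over $\MM_{g,1}$. By Theorem \ref{singthm} and Lemma \ref{nulllem}(iii), the integral of $\de_{N'}$ over the members of this family is zero. By Lemma \ref{nulllem}(ii), the class $[\theta^gt^au^b]$ is null.
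\end{proof}

\begin{proof}[Proof of Theorem \ref{smthm}]
Translations by $J[r]$ act trivially on $A_*(J)$. Indeed, the push-forward along multiplication by $r$ is bijective on $A_*(J)$, by Beauville's decomposition \cite{B}, and composing with such a translation does not change it. Let $\eta$ be the pull-back to $\wt X_N$ of the divisor class $\{E: p\in E\}$. It is invariant under $J[r]$.

Suppose that $N>2g-2$. The map $(E,T)\mapsto T$ makes $\wt X_N$ a projective bundle over a component of $\Pic(C)$, with relative hyperplane class $\eta$. By the projective bundle formula, $J[r]$ acts trivially on $A_*(\wt X_N)$. So every class is pulled back from $\Sym^NC$, and is null by Lemma \ref{pulllem}.

Suppose that $N=2g-2$. The same map is a projective bundle over $J\setminus J[r]$. So every class on $\wt X_N$ differs from its $J[r]$-average by a combination of linear subspaces of the fibres $|\om_C|\times\{T\}$, $T\in J[r]$. The average is null by Lemma \ref{pulllem}, and a whole fibre is null by Lemma \ref{schoenlem}. A proper linear subspace has class $\eta\cap[\Lambda]$, where $\Lambda$ is a linear subspace of one dimension more. Order the points of $E$ and apply \eqref{n2} to $p\times\Lambda$, on which $\gamma$ restricts to $\eta$. We find that $\eta\cap[\Lambda]$ is congruent, modulo null classes, to a class on $Z_{N+r,s}$. The latter is null by the previous case.
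\end{proof}

Theorem \ref{bigN} now follows from Theorems \ref{singthm} and \ref{smthm} and Lemma \ref{nulllem}(i).

\begin{proof}[End of the proof of Theorem \ref{main}]
Pushing \eqref{desc} forward along $\pi$ gives
$$(N+2-2g)\,\de_N=r\,\pi_*m^*\de_{N+r}.$$
By Theorem \ref{bigN} and descending induction, $\de_N=0$ also for $0\le N<2g-2$. Thus all the classes $\de_N$ vanish.

Suppose that some $\de(a)$ is non-zero. Choose $a$ with $N=|a|$ minimal, and then with the number $n$ of markings minimal. By (A3), (A4) and Lemma \ref{lowlem}, all its entries satisfy $1\le a_i\le r-2$. In particular $N>0$ if $g=1$.

We can obtain $a$ from $(1^N)$ by successively merging two entries whose sum is at most $r-2$. Apply Lemma \ref{colllem} at each step. The term with $|I|=2$ has coefficient $1$. By \eqref{dimcond}, the other terms involve twists of total sum less than $N$, so they vanish. Hence $\bde(a)$ is a pull-back of $\de_N$, and $\rho_*\de(a)=0$.

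On the other hand, \eqref{tail} and the minimality of $a$ show that $\de(a)$ restricts to zero on the normalization of every divisor $\Delta_I$. Write $S=S_{g,a}$. The operator $\operatorname{id}-\rho^*\rho_*$ is given by an algebraic correspondence on $S\times S$. This correspondence vanishes on $(S\setminus\bigcup\Delta_I)\times S$, because $\rho$ is an isomorphism there. It is therefore pushed forward from the products of $S$ with the normalizations of the $\Delta_I$, and so it kills $\de(a)$. We conclude that
$$\de(a)=\rho^*\rho_*\de(a)=0,$$
a contradiction. Thus $c=c'$ in genus $g$, and the theorem follows by induction on $g$.
\end{proof}

\begin{rem}
The proof in genus $g$ uses the axioms only in genera at most $g$. So the theorem also holds for collections of classes defined only up to a given genus.

Two of the hypotheses are easily seen to be necessary. Multiplying $\cv$ by the total Chern class of the Hodge bundle preserves (A1)--(A4), so the condition on the codimension cannot be dropped. For $r=2$, consider the collection equal to $1$ when all $a_i=0$ and to $0$ otherwise. It differs from $c^{1/2}$ and satisfies all the axioms except the Ramond case of (A2). So the Ramond factorization axiom proved in \cite{P} cannot be dropped either.
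\end{rem}

\end{document}
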